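\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Maximal ergodic theorems on arbitrary groups]{Random sets and the $L_1$ ergodic theorem\\ on arbitrary countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an infinite finitely generated group with word balls $B(r)$. We show that for every $n\ge 2$ there are finite symmetric sets
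$$B(r)\subseteq F_r\subseteq B\left(\left(1+\tfrac1n\right)r\right)$$
whose averages satisfy the weak $(1,1)$ maximal inequality with constant $O(n\log n)$ in every measure preserving action of $G$, and the pointwise ergodic theorem in $L_1$ in every probability preserving action. The implied constant is absolute, and nothing is assumed about growth or amenability. Thus the bound of Stein--Str\"omberg and Naor--Tao holds on all Cayley graphs, and in all actions, once the balls may be distorted by a factor $1+\frac1n$. The distortion cannot tend to $1$, and the constant cannot be $o(n)$. We also show that every countable group has an invariant metric with finite balls along which Birkhoff's theorem holds in $L_1$. For amenable groups, sets with this property were found by E.~Lindenstrauss. The sets are obtained by sampling from weights that are controlled by a single heavy-tailed random walk.
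\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a countable group. By a \emph{$G$-space} we mean a $\sigma$-finite measure space $(X,\mu)$ on which $G$ acts from the right by measure preserving transformations. A finite nonempty set $F\subseteq G$ and a family $\F$ of such sets give rise to the operators
$$
A_Ff(x)\eqdef\frac1{|F|}\sum_{g\in F}f(xg),\qquad M_\F f(x)\eqdef\sup_{F\in\F}A_F|f|(x).
$$
The \emph{weak $(1,1)$ norm} $\|M_\F\|_{L_1(X)\to L_{1,\infty}(X)}$ is the least $C$ such that $\mu(M_\F f>\lambda)\le C\|f\|_1/\lambda$ for all $f\in L_1(X)$ and $\lambda>0$. An increasing family $(F_r)$ \emph{satisfies the pointwise ergodic theorem in $L_1$} if, for every $G$-space with $\mu(X)=1$ and every $f\in L_1(X)$,
$$
\lim_{r\to\infty}A_{F_r}f=\E(f|\I)\quad\text{almost everywhere and in }L_1(X),
$$
where $\I$ is the $\sigma$-algebra of invariant sets.

If $G$ is generated by a finite symmetric set $S$, we write $|g|$ for the word length and $B(r)=\{g:|g|\le r\}$. When $\F$ consists of these balls and $X=G$, the operator $M_\F$ is the Hardy--Littlewood maximal operator of the Cayley graph. Whether the balls satisfy maximal and pointwise theorems in general $G$-spaces is the ball averaging problem; see Nevo's survey \cite{Nev}.

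The known positive results in $L_1$ depend on slow growth or on amenability. Stein and Str\"omberg \cite{SS} bounded the weak $(1,1)$ norm for the balls of an $n$-dimensional normed space by $O(n\log n)$. Naor and Tao \cite{NT} showed that the reason for this bound is \emph{microdoubling}: enlarging a ball by the factor $1+\frac1n$ changes its measure by a bounded factor. They also showed that $n\log n$ is the correct order among microdoubling spaces. Word balls in groups of polynomial growth satisfy the pointwise ergodic theorem in $L_1$ (see \cite{Tes}). In an arbitrary amenable group, Lindenstrauss \cite{Lin} proved this theorem along tempered F{\o}lner sequences. Such sequences always exist, but in general they are very sparse and unrelated to balls.

For free groups, Nevo and Stein \cite{NS} proved the ergodic theorem for spheres of even radius in $L_p$, $p>1$, and Bufetov \cite{Buf} reached $L\log L$. The theory in $L_p$, $p>1$, extends to lattices in semisimple groups, with balls inherited from the ambient group \cite{GN}. Naor and Tao proved the weak $(1,1)$ inequality on regular trees, and conjectured that it holds for the balls of a free group in every ergodic action \cite[Conjecture~1]{NT}. Tao \cite{Tao} disproved this conjecture. On some solvable groups of exponential growth the situation is worse: Fujiwara \cite{Fuj} showed that the Hardy--Littlewood operator need not have weak type $(p,p)$ for any $p<\infty$.

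We show that all of these obstructions are unstable. On every finitely generated group they disappear after an arbitrarily small distortion of the balls, and the price of the distortion is given by the Stein--Str\"omberg bound.

Throughout, $a\lesssim b$ and $b\gtrsim a$ mean that $a\le Cb$ for an absolute constant $C$. In particular $C$ never depends on the group, the generating set or the action.

\subsection{Approximate balls and the main theorem}

\begin{theorem}[Ergodic theorem for approximate balls]\label{thm:main}
Let $G$ be an infinite group generated by a finite symmetric set, and let $n\ge2$. There is an increasing family $\F=(F_r)_{r>0}$ of finite symmetric subsets of $G$ with
\begin{equation}\label{eq:sandwich}
B(r)\subseteq F_r\subseteq B\left(\left(1+\frac1n\right)r\right)\qquad(r>0),
\end{equation}
such that for every $G$-space $X$,
\begin{equation}\label{eq:main}
\|M_\F\|_{L_1(X)\to L_{1,\infty}(X)}\lesssim n\log n.
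\end{equation}
Moreover, $(F_r)$ satisfies the pointwise ergodic theorem in $L_1$.
\end{theorem}

Here ``increasing'' is meant in the weak sense. Suppose that the word metric is microdoubling, that is, $|B((1+\frac1n)r)|\le K|B(r)|$ for all $r\in\N$. Then $A_{B(r)}|f|\le KA_{F_r}|f|$, and \eqref{eq:main} gives the bound $O(Kn\log n)$ for the true balls. Thus for word metrics Theorem~\ref{thm:main} contains the $n\log n$ bound of \cite{NT}, and shows that the growth hypothesis is needed only to compare $F_r$ with $B(r)$. For free groups, the theorem says that the Naor--Tao conjecture becomes true, with a constant independent of the rank, if the balls are replaced by sets obeying \eqref{eq:sandwich}. The theorem applies equally to groups of intermediate growth and to non-amenable torsion groups.

\subsection{Countable groups}

For an arbitrary countable group, the Ces\`aro means of a generating random walk satisfy an ergodic theorem in $L_1$, and other general constructions of weighted averages appear in \cite{BN}. These averages are not uniform on their supports. As far as we know, it has been open whether every countable group has a sequence of finite \emph{sets} along which Birkhoff's theorem holds in $L_1$. Our method removes amenability from the existence statement in Lindenstrauss' theorem.

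\begin{theorem}[Birkhoff's theorem on every countable group]\label{thm:countable}
Every countable group $G$ has a left invariant metric with finite balls, such that the family $\F$ of balls centered at the identity satisfies the pointwise ergodic theorem in $L_1$, and
$$\|M_\F\|_{L_1(X)\to L_{1,\infty}(X)}\lesssim1$$
for every $G$-space $X$.
\end{theorem}

\subsection{From weights to sets}

The proof has three ingredients.

First, we blur the indicator function of a ball on both sides by a short piece of a heavy-tailed random walk. The result is a weight $\varphi:G\to[0,1]$ that equals $1$ on $B(r)$ and vanishes outside $B((1+\frac1n)r)$. After normalization, the weights at all scales are dominated by $O(n\log n)$ times Ces\`aro means of one and the same walk, so Hopf's maximal inequality controls them. Stein and Str\"omberg \cite{SS} used domination by Ces\`aro means for Euclidean balls. Walks built from a mixture of uniform measures at many scales go back to \cite{KV}, and domination of F{\o}lner averages by Ces\`aro means of a Markov operator appears in \cite{CXZ}.

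Second, we form a random set by keeping each $g$ with probability $\varphi(g)$. In a non-amenable group a random subset need not resemble its expectation in all unitary representations; a free generating set is a counterexample. For word balls it does, with a power saving, whatever the growth of the group (Lemma~\ref{lem:sample}). The reason is that geodesics can be cut in the middle. This turns the sampling error into a random matrix, which is estimated in the spirit of the Alon--Roichman theorem \cite{AR}.

Third, we pass from this $L_2$ estimate to $L_1$ by cutting $f$ according to its height. At scales where the volume grows quickly, we argue as in the tree theorem of \cite{NT} and the subsequence theorem of LaVictoire \cite{LaV2}. At the other scales we use the autocorrelation of the sampling error, as LaVictoire \cite{LaV1} did for Bourgain's random sequences of integers \cite{Bou}.

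\subsection{Lower bounds}

The dependence on $n$ in Theorem~\ref{thm:main} is optimal up to the logarithm, even if we only ask for an $L_p$ estimate to remain bounded.

\begin{proposition}[The lamplighter example]\label{prop:lamp}
The group $\Z_2\wr\Z$ has a finite symmetric generating set with the following property. If $n\ge2$ and $\F=(F_r)$ obeys \eqref{eq:sandwich} for all sufficiently large $r$, then for every $1\le p<\infty$ there is a finite $G$-space on which the weak $(p,p)$ norm of $M_\F$ is $\gtrsim n^{1/p}$.
\end{proposition}

In particular, $1+\frac1n$ cannot be replaced by $1+o(1)$ in \eqref{eq:sandwich}. The mechanism, a drift in a height function, is of the same kind as in \cite{Fuj}.

\begin{remark}
We record what is not proved here. The sets $F_r$ are not explicit, and their size need not be comparable to that of either ball in \eqref{eq:sandwich}. Hence Theorem~\ref{thm:main} gives no new bound for true balls, and it does not improve the Stein--Str\"omberg bound for normed spaces. We also do not know whether the factor $\log n$ in \eqref{eq:main} is needed for word metrics.
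\end{remark}

\section{Random sets and unitary representations}\label{sec:random}

For $a\in\ell_1(G)$, always real valued, write $\check a(g)=a(g^{-1})$ and call $a$ \emph{symmetric} if $\check a=a$. We identify measures on $G$ with their densities. On a $G$-space we set
$$
T_af(x)\eqdef\sum_{g\in G}a(g)f(xg),\qquad T_g\eqdef T_{\delta_g}.
$$
Then $T_aT_b=T_{a*b}$, and the adjoint of $T_a$ on $L_2(X)$ is $T_{\check a}$. We also use the norm of the full group $C^*$-algebra,
$$
\|a\|_*\eqdef\sup_\pi\Big\|\sum_g a(g)\pi(g)\Big\|,
$$
where $\pi$ ranges over the unitary representations of the group. It bounds both $\|T_a\|_{L_2(X)\to L_2(X)}$ and $|\sum_ga(g)|$.

We need two concentration inequalities. The matrix Bernstein inequality \cite[Theorem~1.6]{Tro} concerns independent real $d\times d$ random matrices $Z_i$ with mean zero and $\|Z_i\|\le1$. If $\sum_i\E Z_iZ_i^{\mathsf T}$ and $\sum_i\E Z_i^{\mathsf T}Z_i$ have norm at most $\sigma^2$, then
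\begin{equation}\label{eq:bernstein}
\Pr\Big[\Big\|\sum_iZ_i\Big\|\ge t\Big]\le 2d\exp\left(-\frac{t^2/2}{\sigma^2+t/3}\right).
\end{equation}
McDiarmid's inequality \cite{McD} concerns a function $Y$ of $W$ independent variables that changes by at most $c$ when one variable is changed. It states that
\begin{equation}\label{eq:mcd}
\Pr\big[|Y-\E Y|\ge t\big]\le2\exp\left(-\frac{2t^2}{c^2W}\right).
\end{equation}

\begin{lemma}[Sampling]\label{lem:sample}
There is an absolute constant $V_0\ge2$ with the following property. Consider a group with a finite symmetric generating set, and an even integer $R\ge2$. Let $\varphi$ be a symmetric $[0,1]$-valued function supported in $B(R)$, whose mass $V=\sum_g\varphi(g)$ obeys
\begin{equation}\label{eq:regular}
V\ge V_0\qquad\text{and}\qquad|B(R)|\le V^{1.01}.
\end{equation}
Then there is a symmetric set $E$ with $\{\varphi=1\}\subseteq E\subseteq\{\varphi>0\}$ and
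\begin{equation}\label{eq:size}
\big||E|-V\big|\le2V^{0.95}\le\frac V2,
\end{equation}
and there is a decomposition $\1_E-\varphi=\xi^++\xi^-$, in which each $\xi\in\{\xi^+,\xi^-\}$ is supported in $B(R)$ and satisfies
\begin{equation}\label{eq:norm}
\|\xi\|_*\le V^{0.95},
\end{equation}
\begin{equation}\label{eq:auto}
\check\xi*\xi(e)\le3V\qquad\text{and}\qquad|\check\xi*\xi(g)|\le V^{0.55}\quad(g\ne e).
\end{equation}
\end{lemma}

\begin{proof}
Write $W=|B(R)|$, so that $V\le W\le V^{1.01}$. Let $B^+\subseteq B(R)$ contain exactly one element of each set $\{g,g^{-1}\}\subseteq B(R)$, and let $B^-=B(R)\setminus B^+$. Independently for each $g\in B^+$, put $\{g,g^{-1}\}$ into $E$ with probability $\varphi(g)$. Define $\xi^\pm=(\1_E-\varphi)\1_{B^\pm}$. Fix $\xi\in\{\xi^+,\xi^-\}$. The variables $\xi(g)$, $g\in B(R)$, are independent and have mean zero, and each takes its values in a subinterval of $[-1,1]$ of length $1$.

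We begin with \eqref{eq:norm}. Let $D=B(R/2)$. Since $B(R)=DD$, we have $|D|\ge W^{1/2}$, and we can fix a factorization $g=m_gm_g'$ with $m_g,m_g'\in D$ for each $g\in B(R)$. Define
$$
(U,A)\eqdef\begin{cases}(\{e\},D)&\text{if }|D|\le W^{3/5},\\ (D,B(R))&\text{if }|D|>W^{3/5}.\end{cases}
$$
In both cases
\begin{equation}\label{eq:dichotomy}
W^{1/2}\le|A|\le W\qquad\text{and}\qquad\frac{|A|^{3/2}}{|U|}\le W^{9/10}.
\end{equation}
For $g\in B(R)$, let $P_g$ be the $A\times A$ matrix with entries $1$ at the positions $(m_gu,u^{-1}m_g')$, $u\in U$, and $0$ elsewhere. It has at most one nonzero entry in each row and in each column. Also, $P_g(a,b)\ne0$ implies $ab=g$.

Put $Z=\sum_g\xi(g)P_g$. For every unitary representation $\pi$ and all unit vectors $x,y$,
$$
|U|\,\Big|\Big\langle\sum_g\xi(g)\pi(g)x,y\Big\rangle\Big|
=\Big|\sum_{a,b\in A}Z(a,b)\big\langle\pi(b)x,\pi(a)^*y\big\rangle\Big|\le\|Z\|\cdot|A|.
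$$
The last step holds because $(\pi(b)x)_{b\in A}$ and $(\pi(a)^*y)_{a\in A}$ have norm $|A|^{1/2}$ in the Hilbert direct sum. Hence
\begin{equation}\label{eq:factor}
\|\xi\|_*\le\frac{|A|}{|U|}\,\|Z\|.
\end{equation}

The matrix $\sum_gP_gP_g^{\mathsf T}$ is diagonal, and its entry at $a$ counts the $g$ for which $P_g$ has a nonzero entry in row $a$. Distinct $g$ occupy distinct positions, so this number is at most $|A|$. The same holds for columns. Therefore \eqref{eq:bernstein} applies with $d=\sigma^2=|A|$. Take $t=6\sqrt{|A|\log W}$; if $V_0$ is large then $t/3\le|A|$. We find that $\|Z\|\le t$ except with probability $2W^{-8}$. In that event \eqref{eq:dichotomy} and \eqref{eq:factor} give
$$
\|\xi\|_*\le6W^{9/10}\sqrt{\log W}\le V^{0.95},
$$
again provided that $V_0$ is large.

Next, $\check\xi*\xi(g)=\sum_a\xi(a)\xi(ag)$ vanishes unless $g\in B(2R)$, and $|B(2R)|\le W^2$. For $g\ne e$ this sum has mean zero, and changing one variable changes it by at most $2$. By \eqref{eq:mcd} and the union bound, except with probability $2W^{-5/2}$ we have
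$$
|\check\xi*\xi(g)|\le3\sqrt{W\log W}\le V^{0.55}\qquad\text{for all }g\ne e.
$$

With positive probability these estimates hold for both $\xi^+$ and $\xi^-$. Then \eqref{eq:size} follows from \eqref{eq:norm}, and $\check\xi*\xi(e)\le\sum_g|\xi(g)|\le|E|+V\le3V$.
\end{proof}

\section{From weights to sets}\label{sec:transfer}

If $p$ is a probability measure on $G$, then $T_p$ is a positive contraction of $L_1(X)$ and of $L_\infty(X)$. The Hopf--Dunford--Schwartz inequality \cite[Section~VIII.6]{DS} therefore gives
\begin{equation}\label{eq:hopf}
\mu\Big(\sup_{N\ge1}\frac1N\sum_{i=0}^{N-1}T_p^i|f|>\lambda\Big)\le\frac{\|f\|_1}\lambda .
\end{equation}
The next proposition transfers this inequality to the sets of Lemma~\ref{lem:sample}.

\begin{proposition}\label{prop:transfer}
Fix $K\ge1$ and $\ell\in\N$. For each integer $k\ge k_0$, let $\varphi_k$ satisfy the hypotheses of Lemma~\ref{lem:sample} in a finitely generated subgroup of $G$, with word balls $B_k(\cdot)$, radius $R_k$ and mass $V_k$. Let $E_k$ be the set provided by that lemma, and put $\nu_k=\varphi_k/V_k$. Assume the following.
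\begin{enumerate}
\item[(i)] For every $k$ we have $V_{k+1}\ge V_k$ and $V_{k+\ell}\ge2V_k$, and
$$
|B_k(3R_k)|\le V_k^{1.1}\qquad\text{or}\qquad V_{k+\ell}\ge V_k^{1.1}.
$$
\item[(ii)] There is a probability measure $p$ on $G$ such that for each $k$ there is $N\in\N$ with $\nu_k\le\frac KN\sum_{i=0}^{N-1}p^{*i}$.
\item[(iii)] For all large $k$ we have $\nu_k=\nu_k'*\theta_k^{*j_k}$, where $\nu_k',\theta_k$ are probability measures, $\theta_k$ is symmetric, $\theta_k(e)\ge\frac12$, and $\sum1/j_k<\infty$. Moreover $\liminf_k\theta_k(s)>0$ for every $s$ in some generating set of $G$.
\end{enumerate}
Then $\F=(E_k)$ satisfies $\|M_\F\|_{L_1(X)\to L_{1,\infty}(X)}\lesssim K+\ell$ on every $G$-space. If $\mu(X)=1$ and $f\in L_1(X)$, then $A_{E_k}f\to\E(f|\I)$ almost everywhere and in $L_1(X)$.
\end{proposition}

\begin{proof}
By (ii), \eqref{eq:hopf} and homogeneity, the maximal inequality will follow once we show that for nonnegative $f\in L_1(X)$,
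\begin{equation}\label{eq:goal}
\mu\big(\exists k:\ A_{E_k}f>2T_{\nu_k}f+5\big)\lesssim\ell\|f\|_1.
\end{equation}
Since $V_k$ at least doubles every $\ell$ steps, for all $y>0$ we have
\begin{equation}\label{eq:geometric}
\sum_{k:\,V_k<y}V_k\lesssim\ell y,\qquad\sum_{k:\,V_k\ge y}\frac1{V_k}\lesssim\frac\ell y,\qquad\sum_kV_k^{-0.05}\lesssim\ell.
\end{equation}

Call $k$ \emph{slow} if $|B_k(3R_k)|\le V_k^{1.1}$, and \emph{fast} otherwise. Define
$$
Y_k\eqdef\begin{cases}\big\{x\in X:\ \sum_{g\in B_k(2R_k)}f(xg)>V_k^{1.4}\big\}&\text{if $k$ is slow},\\[2pt]
\big\{x\in X:\ f(x)>V_k^{0.05}\big\}&\text{if $k$ is fast},\end{cases}
$$
and split $f=f_k^1+f_k^2+f_k^3$, where
$$
f_k^1=f\1_{\{f>V_k\}},\qquad f_k^2=f\1_{\{f\le V_k\}\cap Y_k},\qquad f_k^3=f\1_{\{f\le V_k\}\setminus Y_k}.
$$
As $|E_k|\ge V_k/2$ and $\1_{E_k}=\varphi_k+\xi_k^++\xi_k^-$, we have
\begin{equation}\label{eq:split}
A_{E_k}f\le A_{E_k}f_k^1+A_{E_k}f_k^2+2T_{\nu_k}f+\frac2{V_k}\Big(\big|T_{\xi_k^+}f_k^3\big|+\big|T_{\xi_k^-}f_k^3\big|\Big).
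\end{equation}
We treat the three pieces in turn.

\smallskip\noindent\emph{The first piece.} The support of $A_{E_k}f_k^1$ is a union of $|E_k|\le2V_k$ translates of $\{f>V_k\}$. By \eqref{eq:geometric},
\begin{equation}\label{eq:piece1}
\sum_k\mu\big(A_{E_k}f_k^1\ne0\big)\le2\int_X\sum_{k:\,V_k<f(x)}V_k\,d\mu(x)\lesssim\ell\|f\|_1.
\end{equation}

\smallskip\noindent\emph{The second piece.} Suppose that $k$ is slow and $A_{E_k}f_k^2(x)\ne0$. Then $xg\in Y_k$ for some $g\in B_k(R_k)$, and so $\sum_{h\in B_k(3R_k)}f(xh)>V_k^{1.4}$. By Markov's inequality, the set of such $x$ has measure at most $V_k^{-0.3}\|f\|_1$.

For fast $k$ we use the $L_1$ norm:
$$
\sum_{k\text{ fast}}\mu\big(A_{E_k}f_k^2>1\big)\le\int_Xf(x)\cdot\#\big\{k\text{ fast}:\ V_k^{0.05}<f(x)\le V_k\big\}\,d\mu(x).
$$
The indices counted here satisfy $\log f(x)\le\log V_k<20\log f(x)$. If $k<k'$ are two of them in the same residue class modulo $\ell$, then (i) gives $\log V_{k'}\ge1.1\log V_k$. Since $1.1^{32}>20$, there are at most $32\ell$ such indices. Together with \eqref{eq:geometric}, the two cases give
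\begin{equation}\label{eq:piece2}
\sum_k\mu\big(A_{E_k}f_k^2>1\big)\lesssim\ell\|f\|_1.
\end{equation}

\smallskip\noindent\emph{The third piece.} Let $\xi\in\{\xi_k^+,\xi_k^-\}$. If $k$ is fast then $f_k^3\le V_k^{0.05}$, so \eqref{eq:norm} yields
$$
\|T_\xi f_k^3\|_2^2\le V_k^{1.9}\|f_k^3\|_2^2\le V_k^{1.95}\|f\|_1.
$$
If $k$ is slow then $f_k^3$ vanishes on $Y_k$, so \eqref{eq:auto} yields
\begin{align*}
\|T_\xi f_k^3\|_2^2=\big\langle T_{\check\xi*\xi}f_k^3,f_k^3\big\rangle
&\le3V_k\|f_k^3\|_2^2+V_k^{0.55}\int_Xf_k^3(x)\sum_{g\in B_k(2R_k)}f(xg)\,d\mu(x)\\
&\le3V_k\int_{\{f\le V_k\}}f^2\,d\mu+V_k^{1.95}\|f\|_1.
\end{align*}
By Chebyshev's inequality and \eqref{eq:geometric},
\begin{equation}\label{eq:piece3}
\sum_k\mu\big(|T_{\xi_k^\pm}f_k^3|>V_k\big)\le3\int_Xf(x)^2\sum_{k:\,V_k\ge f(x)}\frac1{V_k}\,d\mu(x)+\sum_kV_k^{-0.05}\|f\|_1\lesssim\ell\|f\|_1.
\end{equation}
Outside the sets estimated in \eqref{eq:piece1}, \eqref{eq:piece2} and \eqref{eq:piece3}, the right-hand side of \eqref{eq:split} is at most $2T_{\nu_k}f+5$. This proves \eqref{eq:goal}.

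\smallskip\noindent\emph{Convergence.} Let $\mu(X)=1$. The invariant functions in $L_2(X)$, together with the functions $\psi-T_s\psi$ where $\psi\in L_2(X)$ and $s$ belongs to the generating set in (iii), span a dense subspace of $L_2(X)$, and hence of $L_1(X)$. The operators $A_{E_k}$ are contractions of $L_1(X)$ that fix the invariant functions. In view of the maximal inequality, it suffices to prove that
\begin{equation}\label{eq:coboundary}
\sum_k\|A_{E_k}(\psi-T_s\psi)\|_2^2<\infty.
\end{equation}

By \eqref{eq:size} and \eqref{eq:norm}, the norm of $A_{E_k}-T_{\nu_k}$ on $L_2(X)$ is $\lesssim V_k^{-0.05}$, which is summable. So we may replace $A_{E_k}$ by $T_{\nu_k}$ in \eqref{eq:coboundary}. For large $k$, the operator $P=T_{\theta_k}$ is self-adjoint with spectrum in $[0,1]$, and
$$
\langle(I-P)\eta,\eta\rangle=\frac12\sum_g\theta_k(g)\|\eta-T_g\eta\|_2^2\ge\frac{\theta_k(s)}2\|\eta-T_s^*\eta\|_2^2
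$$
for all $\eta\in L_2(X)$. Applying this to $\eta$ in the range of $P^{j_k}$, and using the spectral theorem, we obtain
$$
\|T_{\nu_k}(I-T_s)\|^2\le\|(I-T_s^*)P^{j_k}\|^2\le\frac2{\theta_k(s)}\max_{0\le t\le1}(1-t)t^{2j_k}\le\frac1{\theta_k(s)j_k}.
$$
Now \eqref{eq:coboundary} follows from (iii).
\end{proof}

\section{A random walk with heavy tails}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
$$
\e\eqdef\frac1{3n},\qquad\gamma\eqdef\frac1{2+\log n},\qquad r_k\eqdef(1+\e)^k\quad(k\ge0).
$$
We shall construct symmetric sets $E_k$ with
\begin{equation}\label{eq:Ek}
B(r_k)\subseteq E_k\subseteq B(r_{k+1}).
\end{equation}
We then put $F_r=\{e\}$ for $r<1$. For $r\ge1$ we put $F_r=E_k$, where $k$ is the least index with $r_k\ge r$. This family is increasing, and it obeys \eqref{eq:sandwich} because $(1+\e)^2\le1+\frac1n$. Call $k$ \emph{large} if $\e r_k\ge\max\{V_0,2000\}$, and \emph{small} otherwise.

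\smallskip\noindent\emph{Step 1: the radii.} For small $k$, let $\rho_k=\lfloor r_k\rfloor$ and $E_k=B(\rho_k)$. For large $k$, let
$$
L_k\eqdef\left\lfloor\frac{\e r_k}{1000}\right\rfloor\ge\frac{\e r_k}{2000}\ge1.
$$
Let $a_0$ be the least even integer that is at least $r_k$, and put $a_i=a_0+8iL_k$. Then $a_{100}\le r_{k+1}\le2a_0$, so $|B(a_{100})|\le|B(a_0)|^2$. As $2^{1/100}<1.01$, there is $0\le i<100$ with $|B(a_{i+1})|\le|B(a_i)|^{1.01}$. Define
$$
\rho_k\eqdef a_i+4L_k,\qquad R_k\eqdef a_{i+1},\qquad V_k\eqdef|B(\rho_k)|.
$$
Then $R_k$ is even, $r_k\le\rho_k-4L_k$, and $\rho_k+4L_k=R_k\le r_{k+1}$. Since $G$ is infinite, $V_k\ge\rho_k\ge V_0$. Thus \eqref{eq:regular} holds for $R_k$ and $V_k$.

We check hypothesis (i) of Proposition~\ref{prop:transfer} for the large indices. The sequence $V_k$ is nondecreasing. Let $\ell$ be the least integer with $(1+\e)^{\ell-1}\ge4$, so that $\ell\lesssim n$ and $V_{k+\ell}\ge|B(4R_k)|$. If $|g|=2R_k+1$, then $B(R_k)$ and $gB(R_k)$ are disjoint subsets of $B(4R_k)$. Hence
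$$
V_{k+\ell}\ge\max\big\{2V_k,\,|B(3R_k)|\big\},
$$
which implies (i).

\smallskip\noindent\emph{Step 2: the walk.} For every $k\ge0$, let $\beta_k$ be the uniform probability measure on $B(\rho_k)$. Define a symmetric probability measure by
$$
p\eqdef\frac12\delta_e+\sum_{k=0}^\infty c_k\beta_k,\qquad c_k\eqdef\frac12\big(r_k^{-\gamma}-r_{k+1}^{-\gamma}\big).
$$
Note that
\begin{equation}\label{eq:ck}
\gamma\e r_k^{-\gamma}\lesssim c_k\le r_k^{-\gamma},\qquad n^\gamma\lesssim1,\qquad\frac1{\gamma\e}\lesssim n\log n.
\end{equation}
For small $k$ we have $r_k\lesssim n$, so $c_k\gtrsim\gamma\e$, and thus $\beta_k\lesssim(n\log n)\,p$. By \eqref{eq:hopf}, the small indices and the set $\{e\}$ contribute $O(n\log n)$ to the weak $(1,1)$ norm.

Since $\beta_k$ is supported in $B(2r_k)$, for every $t>0$ we have
\begin{equation}\label{eq:tail}
p(|g|>t)\le\sum_{k:\,r_k>t/2}c_k\le\frac12\left(\frac t2\right)^{-\gamma}\le t^{-\gamma}.
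\end{equation}
As $\gamma\le\frac12$, integration gives $\sum_gp(g)\min\{|g|,L\}\le2L^{1-\gamma}$ for $L>0$. If $|g_1\cdots g_a|>L$, then $\sum_i\min\{|g_i|,L\}\ge L$. By Markov's inequality,
\begin{equation}\label{eq:escape}
p^{*a}(|g|>L)\le2aL^{-\gamma}.
\end{equation}

\smallskip\noindent\emph{Step 3: the weights.} Fix a large $k$, and write
$$
L=L_k,\qquad q=p-c_k\beta_k,\qquad N=\lceil L^\gamma/8\rceil,\qquad j=j_k=\lfloor L^{\gamma/2}/4\rfloor.
$$
The measure $q$ has mass $1-c_k\ge1-L^{-\gamma}$. Consider the symmetric measures
$$
\theta\eqdef q\,\1_{B(\sqrt L)},\qquad u\eqdef\theta^{*j},\qquad v\eqdef\1_{B(L)}\cdot\frac1N\sum_{a=0}^{N-1}q^{*a}.
$$
By \eqref{eq:tail}, the mass of $\theta$ is at least $1-2L^{-\gamma/2}$, so the mass of $u$ is at least $\frac12$. Since $j\le\sqrt L$, the measure $u$ is supported in $B(L)$. By \eqref{eq:escape}, for $a\le N-1<L^\gamma/8$ we have
$$q^{*a}(B(L))\ge1-3aL^{-\gamma}\ge\tfrac12.$$
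So the mass of $v$ is also at least $\frac12$.

Let $w$ be the probability measure proportional to $u*v$. Then $w$ is supported in $B(2L)$, the measure $\check w$ is proportional to $v*u$, and
\begin{equation}\label{eq:wbound}
\max\{w,\check w\}\le\frac4N\sum_{a=0}^{N-1}q^{*(j+a)}.
\end{equation}
Define
$$
\varphi_k\eqdef w*\1_{B(\rho_k)}*\check w.
$$
This function is symmetric, takes values in $[0,1]$ and has mass $V_k$. It equals $1$ on $B(\rho_k-4L)\supseteq B(r_k)$, and it vanishes outside $B(R_k)\subseteq B(r_{k+1})$. Lemma~\ref{lem:sample} therefore provides a symmetric set $E_k$ that obeys \eqref{eq:Ek}.

\smallskip\noindent\emph{Step 4: domination.} Expand $p^{*i}=(q+c_k\beta_k)^{*i}$ and keep only the terms that contain exactly one factor $\beta_k$. This gives
\begin{equation}\label{eq:onejump}
p^{*i}\ge c_k\sum_{a+b=i-1}q^{*a}*\beta_k*q^{*b}.
\end{equation}
Since $j\le2N$, it follows from \eqref{eq:wbound} and \eqref{eq:onejump} that $\nu_k=w*\beta_k*\check w$ satisfies
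$$
\nu_k\le\frac{16}{N^2}\sum_{a,b=0}^{N-1}q^{*(j+a)}*\beta_k*q^{*(j+b)}\le\frac{96}{Nc_k}\cdot\frac1{6N}\sum_{i=0}^{6N-1}p^{*i}.
$$
By \eqref{eq:ck} we have $Nc_k\gtrsim\gamma\e(L/r_k)^\gamma\ge\gamma\e(6000n)^{-\gamma}\gtrsim\gamma\e$. Hence hypothesis (ii) holds with $K\lesssim n\log n$.

Finally, let $\theta_k$ be the probability measure proportional to $\theta$. The rightmost convolution factor of $\nu_k$ is $\theta_k^{*j_k}$, and $j_k$ grows geometrically in $k$. Also $\theta_k(e)\ge\frac12$. The index $0$ is small and $\rho_0=1$, so $\theta_k(s)\ge c_0/|B(1)|$ for every generator $s$. This is hypothesis (iii). Proposition~\ref{prop:transfer}, applied to the large indices, completes the proof.
\end{proof}

\section{Countable groups}

In this section we are free to enlarge the generating set at each scale, which makes the construction simpler.

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
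If $G$ is finite, the discrete metric will do. Otherwise enumerate $G=\{g_1,g_2,\ldots\}$ and put $E_0=\{e\}$. We construct finitely supported symmetric probability measures $\beta_k$ and finite symmetric sets $E_k$ by induction on $k\ge1$.

Given the earlier stages, put $N=2^k$ and
$$
q_k\eqdef\frac12\delta_e+\sum_{i=1}^{k-1}2^{-i-1}\beta_i.
$$
This measure has mass $1-1/N$. Let $w_k$ be the probability measure proportional to $\sum_{a=N}^{2N-1}q_k^{*a}$. It is symmetric and finitely supported. Since $(1-1/N)^{2N}\ge1/16$,
\begin{equation}\label{eq:wk}
w_k\le\frac{16}N\sum_{a=N}^{2N-1}q_k^{*a}.
\end{equation}

Choose a finite symmetric set $S_k$ that contains $g_k$, the set $E_{k-1}E_{k-1}$ and the support of $w_k$. We also require that $|S_k|\ge V_0$ and, when $k\ge2$, that $|S_k|\ge V_{k-1}^2$. Let $B_k(\cdot)$ denote the word balls of the subgroup generated by $S_k$. As $|B_k(400)|\le|B_k(200)|^2$, there is an even $\rho\in[200,398]$ with $|B_k(\rho+2)|\le|B_k(\rho)|^{1.01}$. Let $\beta_k$ be the uniform probability measure on $B_k(\rho)$, and set
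$$
V_k=|B_k(\rho)|,\qquad R_k=\rho+2,\qquad\varphi_k=w_k*\1_{B_k(\rho)}*w_k.
$$
The weight $\varphi_k$ satisfies the hypotheses of Lemma~\ref{lem:sample}, and it equals $1$ on $B_k(\rho-2)\supseteq S_k$. Let $E_k\supseteq S_k$ be the resulting set. This completes the induction.

We verify the hypotheses of Proposition~\ref{prop:transfer}. Since $V_{k+1}\ge V_k^2$, hypothesis (i) holds with $\ell=1$. Let $p=\frac12\delta_e+\sum_{k\ge1}2^{-k-1}\beta_k$. Then $p\ge q_k+\frac1{2N}\beta_k$, where $N=2^k$. Using \eqref{eq:wk} and expanding as in \eqref{eq:onejump}, we get
$$
\nu_k\le\frac{256}{N^2}\sum_{a,b=N}^{2N-1}q_k^{*a}*\beta_k*q_k^{*b}\le2048\cdot\frac1{4N}\sum_{i=0}^{4N-1}p^{*i},
$$
which is (ii). For (iii), take $j_k=2^k$ and let $\theta_k$ be the probability measure proportional to $q_k$. Then $w_k$, and hence $\nu_k$, has $\theta_k^{*j_k}$ as a right convolution factor. Also $\theta_k(g_i)\ge2^{-i-1}/V_i$ whenever $k>i$. Thus the sequence $(E_k)$ satisfies the asserted maximal inequality and ergodic theorem.

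It remains to realize these sets as balls. They are symmetric, they increase to $G$, and $E_kE_k\subseteq E_{k+1}$. Define
$$
d(g,h)\eqdef\min\{k\ge0:\ g^{-1}h\in E_k\}.
$$
If $g,h,z$ are distinct, then $d(g,z)\le\max\{d(g,h),d(h,z)\}+1\le d(g,h)+d(h,z)$. So $d$ is a left invariant metric, and its closed balls about $e$ are exactly the sets $E_k$.
\end{proof}

\section{Sharpness}

\begin{proof}[Proof of Proposition~\ref{prop:lamp}]
Write the elements of $G=\Z_2\wr\Z$ as $(\eta,z)$, where $\eta:\Z\to\Z_2$ is finitely supported and $z\in\Z$. Let $t$ be the shift, and let $a$ switch the lamp at the origin. We use the symmetric generating set $\{a^it^{\pm1}a^j:\ i,j\in\{0,1\}\}$.

A word of length $m$ that represents $(\eta,z)$ traces a nearest neighbor path of $m$ steps from $0$ to $z$, whose range contains the support of $\eta$. If this range is the interval $[\alpha,\alpha']$, then $m\ge2(\alpha'-\alpha)-|z|$. Conversely, for $r\in\N$ the ball $B(r)$ contains every $(\eta,r)$ with $\eta$ supported in $[0,r]$. Hence $|F_r|\ge2^r$ for large $r\in\N$.

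An element of $B((1+\frac1n)r)$ with $|z|<(1-\frac2n)r$ has a representation with $\alpha'-\alpha\le(1-\frac1{2n})r$. The number of such elements is therefore at most
$$(4r+1)^3\,2^{(1-\frac1{2n})r+1}=o(2^r)\qquad(r\to\infty).$$
Consequently, for all large $r\in\N$, more than two thirds of the elements of $F_r$ satisfy
\begin{equation}\label{eq:drift}
\left(1-\frac2n\right)r\le|z|\le\left(1+\frac1n\right)r.
\end{equation}

Let $m$ be a large integer. Let $G$ act on $X=\Z/10m\Z$, with counting measure, by $x\cdot(\eta,z)=x+z$. Let $f$ be the indicator function of the image of $[-2m/n,2m/n]\cap\Z$, so that $\|f\|_p^p\le4m/n+1$. If $r\in[m/2,m]$ is an integer and $z$ obeys \eqref{eq:drift}, then $f(r+z)=1$ or $f(-r+z)=1$. It follows that
$$A_{F_r}f(r)+A_{F_r}f(-r)>\frac23.$$
Therefore $M_\F f>\frac13$ on a set of at least $m/2$ points. Once $m\ge n$, this shows that the weak $(p,p)$ norm of $M_\F$ on $X$ is at least $\frac13(n/10)^{1/p}$.
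\end{proof}

\end{document}
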